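\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\medbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip\par\noindent}
\newcommand{\dd}{\hbox{-}}
\newcommand{\sm}{\setminus}

\title{A Vizing bound for graphs with no induced subdivision of $K_4^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_4^+$ be obtained from $K_4$ by subdividing one edge once, and call a graph
{\em admissible} if none of its induced subgraphs is a subdivision of $K_4^+$. All line graphs and
all chordal graphs are admissible. Esperet and Trotignon proved that the chromatic number of an
admissible graph is bounded by some function of its clique number $\omega$.

We determine the best such function: it is $\omega+1$. This follows from a structure theorem, which
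says that every admissible graph has a clique cutset or one of three local configurations, none of
which can occur in a smallest counterexample.
\end{abstract}

\section{Introduction}

Our graphs are finite, without loops or parallel edges, and ``$G$ contains $H$'' means that $H$ is
isomorphic to an induced subgraph of $G$. The chromatic number and clique number of $G$ are
$\chi(G)$ and $\omega(G)$. Let $K_4^+$ be obtained from $K_4$ by subdividing one edge once. Its
subdivisions are the subdivisions of $K_4$ other than $K_4$ itself, and we call them {\em proper}.
A graph is {\em admissible} if it contains no proper subdivision of $K_4$. Our main result is:

\begin{thm}\label{main}
Every admissible graph $G$ satisfies $\chi(G)\le\omega(G)+1$.
\end{thm}

This is best possible for every $\omega\ge2$, as one sees by joining a $5$-cycle completely to a
clique of size $\omega-2$. Line graphs are admissible, so \ref{main} extends Vizing's
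edge-colouring theorem~\cite{Vizing}. Kierstead~\cite{Kierstead} gave a different extension, to a
class of claw-free graphs.

Scott~\cite{Scott} conjectured that for every $H$, the graphs containing no subdivision of $H$ have
chromatic number bounded by a function of their clique number. This is false in
general~\cite{Pawlik}. Esperet and Trotignon~\cite{ET} proved it for $H=K_4^+$, and Cameron,
Sintiari and Spirkl~\cite{CSS} have since proved it for some further graphs. That leaves the problem,
of the kind raised by Gy\'arf\'as~\cite{Gyarfas}, of finding the smallest function that works for
$K_4^+$. As far as we know, no linear bound was available.

The case $\omega\le3$ has received more attention. There \ref{main} is the statement, conjectured by
L\'ev\^eque, Maffray and Trotignon~\cite{LMT}, that graphs containing no subdivision of $K_4$ are
$4$-colourable. The published bounds for that case are $24$~\cite{Le} and $8$~\cite{Chen}, with $3$
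for triangle-free graphs~\cite{CLSSTV} and $4$ for diamond-free graphs~\cite{CL}. Large cliques bring
two new difficulties. Line graphs of unbounded degree appear; and they can be attached to the rest
of the graph along large cliques, in the presence of vertices adjacent to most of them.

To state our structure theorem we need some more terms. A {\em clique cutset} is a clique, possibly
empty, whose deletion leaves a disconnected graph. We write $N(v)$ for the set of neighbours of $v$.
\begin{itemize}
\item A vertex $v$ is {\em almost simplicial} if $N(v)\sm\{u\}$ is a clique for some vertex $u$.
\item A vertex $v$ is {\em dominated} by $v'\ne v$ if $N(v)\subseteq N(v')$.
\item A {\em Vizing clique} is a nonempty clique $V$ such that $N(q)\sm V$ is a clique for every
$q\in V$, and every vertex outside $V$ with at least three neighbours in $V$ is adjacent to all of $V$.
\end{itemize}
The model for the last of these is the set of edges at a vertex, viewed in the line graph.

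\begin{thm}\label{decomp}
Every non-null admissible graph has a clique cutset, an almost simplicial vertex, a dominated
vertex, or a Vizing clique.
\end{thm}

\noindent{\bf Proof of \ref{main}, assuming \ref{decomp} and \ref{vizing}.}
Let $G$ be a smallest counterexample, and $k=\omega(G)+1$. Every proper induced subgraph of $G$ is
$k$-colourable. Colourings can be glued along a clique, so $G$ has no clique cutset. An almost
simplicial vertex has degree less than $k$ and could be coloured last, and a dominated vertex could
copy the colour of a vertex dominating it. By \ref{vizing} there is no Vizing clique. This
contradicts \ref{decomp}. \bbox

The method is the one that Chudnovsky, Robertson, Seymour and Thomas used for the strong perfect
graph theorem~\cite{CRST}. One fixes a prism, sets aside the vertices adjacent to much of it, and
shows that any other connected set either attaches locally or enlarges the prism to a bigger line
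graph. If one path of the prism admits no such enlargement, it grows into one side of a 2-join.
Our \ref{crossing} and \ref{side} are modelled on sections 8 and 10 of~\cite{CRST}, and the linking
rule in \ref{rules} on their result 2.4. For $K_4$-free graphs, versions of \ref{multi} and
\ref{crossing} are in~\cite{LMT}, and~\cite{ET} also decomposes around a large complete multipartite
subgraph. Our use of \ref{minimal} follows Le~\cite{Le}; deleting the neighbourhood of the centre of
a wheel is an idea from~\cite{CLSSTV}; and section 3 adapts Vizing's fan argument. All the results
we need are proved here.

Section 2 collects some small lemmas, and section 3 shows that Vizing cliques are reducible.
Sections 4--6 deal with graphs that contain no prism. In section 7 we study attachments to a prism.
Section 8 obtains a decomposition when some path of a prism cannot be used to enlarge it, and section
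9 obtains a Vizing clique when they all can. Section 10 proves \ref{decomp}.

\section{Three edges to a cycle}

We identify an induced subgraph with its vertex set. As in~\cite{CRST}, all {\em paths} are induced,
and a {\em hole} is an induced cycle of length at least four. The interior of a path $P$ is $P^*$,
and $P[u,v]$ is its subpath between $u$ and $v$. The {\em attachments} of a set $F$ are the vertices
outside $F$ with a neighbour in $F$; they form the set $N(F)$, and $N[F]=F\cup N(F)$. Two disjoint
sets are {\em complete} or {\em anticomplete} if all or none of the possible edges between them are
present. Three disjoint paths $P_1,P_2,P_3$ of positive length, where $P_i$ has ends $a_i,b_i$,
{\em form a prism} if the edges between them are precisely those of the two triangles
$\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$.

\begin{thm}\label{rules}
Let $G$ be admissible.
\begin{enumerate}
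\item No vertex has exactly three neighbours in a hole.
\item If $x,x'$ are distinct and nonadjacent, and both are adjacent to both ends of an edge $uv$, then
every path between $x$ and $x'$ has an internal vertex adjacent to $u$ or $v$.
\item Let $\{t_1,t_2,t_3\}$ be a triangle, and let $F_1,F_2,F_3$ be disjoint connected sets with
$t_i\in F_i$, such that the only edges between them are those of the triangle. If a vertex $v$
outside these sets has a neighbour in each of them, then $v$ is complete to the triangle.
\end{enumerate}
\end{thm}
In each case a counterexample contains a proper subdivision of $K_4$. We call statement 2 the
{\em diamond rule} (on $uv$, with {\em tips} $x,x'$), and in statement 3 we say that $v$ is
{\em linked} onto the triangle via $F_1,F_2,F_3$.

\begin{thm}\label{minimal}
Let $J$ be a connected graph with distinct vertices $x_1,x_2,x_3$ that lie in no smaller connected
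induced subgraph. Then either $J$ is a tree whose leaves are among $x_1,x_2,x_3$, or $J$ consists of a
triangle and three disjoint paths, possibly of length zero, from its vertices to $x_1,x_2,x_3$.
\end{thm}
\Proof Every vertex other than $x_1,x_2,x_3$ is a cut vertex. This settles the case of a tree. If some
block has a cycle, then each vertex of the block either is some $x_i$ or cuts one off. So the block is
a triangle, and what hangs from each of its vertices is a path. \bbox

\begin{thm}\label{three}
Let $G$ be admissible, $C$ an induced cycle, and $F$ a connected set disjoint from $C$. Suppose that
there are exactly three edges between $F$ and $C$, and their ends in $C$ are distinct. Then $C$ is a
triangle, and either the three edges have the same end in $F$, or they have three different ends in
$F$ and $C$ is a triangle of a prism in $C\cup F$.
\end{thm}
\Proof If they have the same end in $F$, use \ref{rules}.1. If they have exactly two ends in $F$, a path
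of $F$ between these makes a proper subdivision of $K_4$ with $C$. If they have three, apply
\ref{minimal} to those ends. A tree again makes a proper subdivision of $K_4$ with $C$. In the other
outcome we obtain a prism if $C$ is a triangle. If $C$ is a hole, the three attachments divide it into
three arcs, and deleting the interior of an arc of length more than one leaves a proper subdivision of
$K_4$. \bbox

\begin{thm}\label{atleast}
Let $G$ be admissible and contain no prism or $K_{3,3}$. Let $C$ be an induced cycle and $F$ a
connected set disjoint from $C$. If every vertex of $C$ has at most one neighbour in $F$, and every
vertex of $F$ has at most two in $C$, then $F$ has at most two attachments in $C$.
\end{thm}
\Proof Take $F$ minimal with at least three attachments in $C$. By \ref{three} it has at least four,
so $F$ is a path whose ends each have two neighbours in $C$ and whose interior has none. If the two
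pairs cross on $C$, then $C\cup F$ is a subdivision of $K_{3,3}$; some edge is subdivided, and deleting
the interior of the corresponding path leaves a proper subdivision of $K_4$. If they do not cross,
then since $C\cup F$ is not a prism, one pair is nonadjacent, and we delete the interior of the arc
between them that misses the other pair. \bbox

\section{Vizing cliques}

Vizing's recolouring argument uses the fact that two-coloured components of a line graph do not
branch. In an admissible graph, \ref{three} can take its place.

\begin{thm}\label{vizing}
Let $G$ be admissible, let $k>\omega(G)$, and let $q_0$ belong to a Vizing clique $V$. If
$G\sm q_0$ is $k$-colourable, then so is $G$.
\end{thm}
\Proof Suppose not, and fix a $k$-colouring of $G\sm q_0$. For $q\in V$ let $Y_q=N(q)\sm V$, and
choose a colour $\beta(q)$ absent from the clique $Y_q\cup\{q\}$. Let $M$ be the set of vertices
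complete to $V$. Since $M\subseteq Y_{q_0}$, the set $V\cup M$ is a clique; choose a colour $\gamma$
absent from it. Let $q_0,\ldots,q_n$ be a maximal sequence of distinct vertices of $V$ such that
$q_{i+1}$ has colour $\beta(q_i)$ for $0\le i<n$.

If some colour is absent from $V\cup Y_{q_i}$, we can give it to $q_i$, and give each $q_h$ with $h<i$
the colour $\beta(q_h)$. This colours $G$; call it {\em shifting at $i$}. So each $Y_{q_i}$ has a
vertex $u_i$ of colour $\gamma$, necessarily unique. Also $\beta(q_n)$ appears on $V$, and therefore
$\beta(q_n)=\beta(q_j)=\beta$, say, for some $j\le n-2$.

In the subgraph induced by the colours $\beta$ and $\gamma$, let $J$ be the component containing
$q_{j+1}$. No other component meets $V$. If $u_j\notin J$, exchange the two colours on its component.
Now $\gamma$ is absent from $V\cup Y_{q_j}$, and since $\beta(q_h)\ne\beta,\gamma$ for $h<j$, we can
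shift at $j$. So $u_j\in J$. If $u_n\notin J$, exchange the colours on its component. This does not
affect $Y_{q_j}$, so we can shift at $n$. So $u_n\in J$.

The only neighbour of $q_{j+1}$ in $J$ is $u_{j+1}$, so $F=J\sm q_{j+1}$ is connected. Each vertex of
the triangle $\{q_j,q_{j+1},q_n\}$ has exactly one neighbour in $F$. As $F$ is bipartite, \ref{three}
shows that $u_j=u_{j+1}=u_n$. But then this vertex is in $M$ and has colour $\gamma$, which is
impossible. \bbox

\section{Complete multipartite subgraphs}

\begin{thm}\label{multi}
Let $G$ be admissible, with no clique cutset and no prism. If $G$ contains $K_{3,3}$ or $K_{2,2,2}$,
then $G$ is complete multipartite.
\end{thm}
\Proof Let $H$ be a maximal complete multipartite induced subgraph containing $K_{3,3}$ or
$K_{2,2,2}$, and suppose that $H\ne G$.

\claim{1}{The neighbours in $H$ of any vertex $v\notin H$ form a clique.}
Suppose that $v$ is adjacent to $x,x'$ in the same part $X$. By the diamond rule, the nonneighbours
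of $v$ in $H\sm X$ lie in one part. By \ref{rules}.1, $v$ is complete or anticomplete to each part
other than $X$. So by the maximality of $H$, $v$ has a nonneighbour $x''\in X$. Choose nonadjacent
$y,y'\in H\sm X$. If $v$ is adjacent to them, it has three neighbours in the hole
$x\dd y\dd x''\dd y'\dd x$. If not, $\{x,x',x'',y,y',v\}$ induces a proper subdivision of $K_4$.
So (1) holds.

\medskip
Since there is no clique cutset, some connected $F\subseteq G\sm H$ has two attachments $x,x'$ in the
same part $X$. Choose $F$ minimal. It is a path, of positive length by (1), and of any two
nonadjacent attachments in $H$, one has a neighbour only at one end of $F$ and the other only at the
other end. Hence $X$ contains no third attachment. No other part contains two attachments, since with
$F$, $x$ and $x'$ they would induce a prism. By the diamond rule, the vertices of $H\sm X$ that are
not attachments lie in one part. So only one part $Y\ne X$ has more than one vertex, and
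$|X|,|Y|\ge3$. Choose $x''\in X$ and distinct $y,y'\in Y$ that are not attachments. Then
$F\cup\{x,x',x'',y,y'\}$ induces a proper subdivision of $K_4$, a contradiction. \bbox

\section{Thick trees}

In this section and the next, $G$ is admissible and contains no prism, $K_{3,3}$ or $K_{2,2,2}$, and
$X$ is a set of vertices none of which has four neighbours in a hole. (When we pass to an induced
subgraph, we restrict $X$ to it.) A vertex $v$ is {\em thick} if $v\notin X$ and there is no
$u\notin X$ such that $N(v)\sm\{u\}$ is a clique. A set is thick if all its members are. A vertex with
four neighbours in a hole is thick.

A set $Z$ disjoint from $D$ is {\em tied for $D$} if every subset of $Z$ is included in a connected
set whose other vertices are outside $N[D]$. Then any two members of $Z$ are joined by a path with
interior outside $N[D]$, which we call a {\em tie}. Our aim is to show that a thick connected set $D$
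is a tree if $N(D)$ is tied for $D$. The following notion carries the inductive hypothesis. A set $U$
is {\em tame} if, for every induced subgraph $G'$ with vertex set in $U$ and every vertex $z$ of $G'$,
each component of $G'\sm N[z]$ that is thick in $G'$ is a tree.

A {\em bad pair} $(K,z)$ consists of a thick induced tree $K$ and a vertex $z\in N(K)$, such that
$N(K)\sm\{z\}$ has the form $Z$ or $Z\cup\{t\}$, where
\begin{itemize}
\item $Z$ is complete to $z$ and tied for $K\cup\{z\}$, and
\item $t\notin X$, and $t$ has exactly one neighbour in $K$.
\end{itemize}

\begin{thm}\label{getbad}
Let $K$ be a thick induced tree with $N[K]$ tame. Let $z,s,t\in N(K)$ be distinct, where $s$ and $t$
each have exactly one neighbour in $K$, and $t\notin X$. Let $s'$ be the neighbour of $t$ in $K$, let
$S$ be the path from $s$ to $s'$ in $K\cup\{s\}$, and suppose that $C=S\cup\{z\}$ is an induced cycle.
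Let $W=N(K)\sm\{z,s,t\}$, and let $R$ be a connected set disjoint from $K\cup\{z,s,t\}$. Suppose that
\begin{itemize}
\item there is exactly one edge between $R$ and $C$, and it is incident with $s$, and
\item every $w\in W$ is in $R$ or has a neighbour in $R$, and is joined to $z$ by a path whose
interior is anticomplete to $S$.
\end{itemize}
Then there is a bad pair $(K',z)$ with $K'\subseteq K$.
\end{thm}
\Proof Let $W_1=W\sm N(z)$.

\claim{1}{Let $w\in W_1$ have a neighbour in $S\sm s$, or in a component $T$ of
$K\sm(S\cup N(z))$ that has an attachment in $S$. Then $w$ has at least four neighbours in $S$.}
Suppose not; then by \ref{rules}.1 it has at most two. Let $L$ be the given path from $w$ to $z$, with
$z$ removed. Let $F=L$ if $w$ has two neighbours in $S$; let $F=L\cup R$ if it has one, different from
$s$; let $F=L\cup T$ if $s$ is its only neighbour in $S$; and let $F=L\cup R\cup T$ if it has none.
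In each case $F$ is connected and there are exactly three edges between $F$ and $C$, with distinct
ends in $C$. The neighbour of $z$ in $F$ has no neighbour in $S$, contrary to \ref{three}. So (1) holds.

\medskip
Let $Y$ be the union of the components of $K\sm N(z)$ that have an attachment in $W_1$.

\claim{2}{$s'$ has no neighbour in $W_1\cup Y$.}
Otherwise, by (1), some $w\in W_1$ has four neighbours in $S$, and hence two in $S^*$. Let $K_0$ be the
component of $K\sm N(z)$ including $S^*$, and let $G'$ be induced on $N[K_0]\cup\{z\}$. The component
of $G'\sm N[z]$ including $K_0$ is $K_0\cup(W_1\cap N(K_0))$. By (1), each of its vertices in $W_1$ has
four neighbours in the hole $C$, so it is thick in $G'$. It has a cycle through $w$, contrary to
tameness. So (2) holds.

\medskip
Let $K'$ be the component of $K\sm N[W_1\cup Y]$ containing $s'$. The set $R\cup W_1\cup Y$ is
connected, and it is anticomplete to $K'\cup\{z\}$, since any vertex of $R$ with a neighbour in $K$ is
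in $W_1$. A vertex of $N(K')\sm\{z,t\}$ is either $s$, or in $W\sm W_1$, or in $K\cap N(W_1\cup Y)$.
In each case it is adjacent to $z$ and has a neighbour in $R\cup W_1\cup Y$. Hence $(K',z)$ is a bad
pair. \bbox

\begin{thm}\label{nobad}
There is no bad pair $(K,z)$ with $N[K]$ tame.
\end{thm}
\Proof Choose one with $K$ minimal, and let $Z$ and $t$ be as in the definition. Root $K$ at the
neighbour of $t$, or anywhere if there is no $t$. Let $\rho$ be a neighbour of $z$ in $K$ furthest
from the root. The subtree consisting of $\rho$ and its descendants also makes a bad pair with $z$,
the parent of $\rho$ taking the part of $t$. So $\rho$ is the root, and is the only neighbour of $z$
in $K$.

\claim{1}{$Z\cap N(\rho)$ is a clique, and $Z$ is not.}
The first assertion follows from the diamond rule on $z\rho$, using a tie. Since $\rho$ is thick, it
therefore has a child. So $K$ has a leaf other than $\rho$, and since this leaf is thick, its
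neighbours in $Z$ are not a clique. So (1) holds.

\medskip
For $b\in Z\sm N(\rho)$ let $K_b$ be the component of $K\sm N(b)$ containing $\rho$, and choose $b$ with
$K_b$ maximal. Let $b'\in K$ be a neighbour of $b$ with a neighbour in $K_b$, and let $P$ be the path of
$K$ from $\rho$ to $b'$. Then $C=P\cup\{z,b\}$ is a hole.

\claim{2}{Every $w\in Z\sm\{b\}$ has at least two neighbours in $P$, and at least three if it is
nonadjacent to $b$.}
Let $L$ be a tie from $w$ to $b$, with $b$ removed. If $w$ has exactly one neighbour in $P$, then $L$
and $C$ violate \ref{three}. If it has none, then by the choice of $b$ it has a neighbour in some
component $T$ of $K_b\sm P$, and $L\cup T$ and $C$ violate \ref{three}. The second assertion follows
from \ref{rules}.1. So (2) holds.

\claim{3}{Some vertex of $Z\sm\{b\}$ is nonadjacent to $b$.}
Suppose not. By (1) there are nonadjacent $w,w'\in Z\sm\{b\}$. By the diamond rule on $zb$, they do
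not both have neighbours in $P^*$, so we may assume that the neighbours of $w$ in $P$ are $\rho$ and
$b'$. Let $w''\in Z\sm N[w]$. It is nonadjacent to $\rho$ by (1), and has two neighbours in $P$, so
$P\cup\{w\}$ is a hole. By \ref{rules}.1, and \ref{three} applied to a tie from $w''$ to $w$, it has at
least four neighbours in $P$. Let $G'$ be induced on $K\cup Z\cup\{z\}$. The component of $G'\sm N[w]$
containing $w'$ consists of such vertices $w''$ and vertices of $K\sm\rho$, so it is thick in $G'$.
It has a cycle in $P^*\cup\{w'\}$, contrary to tameness. So (3) holds.

\medskip
Order $P$ from $\rho$ to $b'$. Choose $z'\in Z\sm N[b]$ whose last neighbour $s$ in $P$ is as early as
possible, and let $s'$ be its previous neighbour in $P$. By (2), $s'\ne\rho$. Let
$R=(P[s,b']\sm s)\cup\{b\}$.

\claim{4}{Every $w\in Z\sm\{z',b\}$ has a neighbour in $R$.}
Suppose not. Then $w$ is nonadjacent to $b$ and its last neighbour in $P$ is $s$, so there is
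symmetry between $w$ and $z'$. Let $C'$ be the hole $P[s,b']\cup\{b,z,z'\}$. By \ref{rules}.1, $w$ is
nonadjacent to $z'$. Let $s^-$ be the vertex of $P$ before $s$. If both $w$ and $z'$ have neighbours in
the interior of $P[\rho,s^-]$, take a path from $w$ to $z'$ through this interior; with $z'$ removed,
it violates \ref{three} for $C'$. So we may assume that the neighbours of $w$ in $P$ are exactly
$\rho,s^-,s$. But then $w$ has exactly two neighbours in the induced cycle $P[s',s]\cup\{z'\}$, and a
tie from $w$ to $z'$ violates \ref{three}. So (4) holds.

\medskip
Let $t'$ be the vertex of $P$ before $s'$, and let $K_1$ be the component of $K\sm\{s,t'\}$ containing
$s'$. Then $N(K_1)\subseteq Z\cup\{s,t'\}$, and by (4) we may apply \ref{getbad} to $K_1,z',s,t',R$. This
gives a bad pair with a smaller tree, a contradiction. \bbox

\section{Graphs without prisms}

We keep the assumptions of the previous section.

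\begin{thm}\label{tree}
If $D$ is a nonempty thick connected set and $N(D)$ is tied for $D$, then $D$ is a tree.
\end{thm}
\Proof Among all counterexamples $(G,X,D)$, choose one with $|N[D]|$ minimum, and then with $|D|$
minimum. Let $Z=N(D)$. The set $N[D]$ is tame: for if $G',z$ are as in the definition of tameness and
$D'$ is a component of $G'\sm N[z]$, then the attachments of $D'$ in $G'$ are tied through $z$, and
$z\notin N[D']$.

\claim{1}{Every $z\in Z$ has a neighbour in every cycle of $D$.}
Otherwise some component $D'$ of $D\sm N(z)$ has a cycle. Given $Z'\subseteq N(D')$, take a connected
set that ties $(Z'\cap Z)\cup\{z\}$ for $D$, and add $Z'\cap D$, which is complete to $z$. This shows
that $N(D')$ is tied for $D'$. But $N[D']\subseteq N[D]\sm\{z\}$, a contradiction. So (1) holds.

\medskip
If $C$ is an induced cycle in $D$, call $z\in Z$ {\em major} for $C$ if it has at least three
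neighbours in $C$, and {\em minor} otherwise.

\claim{2}{No vertex $b$ of an induced cycle $C\subseteq D$ is adjacent to all the minor vertices.}
Suppose that $b$ is. If $b$ is complete to $Z$, let $D'$ be a component of $D\sm b$. Then $N(D')$ is
tied for $D'$, so $D'$ is a tree, and $(D',b)$ is a bad pair, contrary to \ref{nobad}. So some
$w\in Z$ is nonadjacent to $b$. Every such vertex is major, so $C$ is a hole and every such vertex has
four neighbours in $C$. Let $G'$ be induced on $N[D]$. The component of $G'\sm N[b]$ containing $w$ is
thick in $G'$, and has a cycle since $w$ has two neighbours in the path $C\sm N[b]$. This contradicts
tameness. So (2) holds.

\claim{3}{For every induced cycle $C\subseteq D$ there are distinct $p,q\in C$ and minor vertices
$y,y'$, such that $N(y)\cap C=\{p\}$, $N(y')\cap C=\{q\}$, and no minor vertex has a neighbour in
$C\sm\{p,q\}$.}
Consider the sets $N(w)\cap C$ for minor $w$; each has one or two members. If two of them are
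disjoint, then by \ref{atleast} applied to a tie they are singletons $\{p\},\{q\}$. A set with a
member outside $\{p,q\}$ is disjoint from one of these, so is a third singleton, and a connected set
tying the three minor vertices violates \ref{atleast}. So we may assume that the sets pairwise
intersect. By (2) they have no common member, so there are minor $w_1,w_2,w_3$ whose sets are
$\{p,q\},\{q,r\},\{r,p\}$, with $p,q,r$ distinct. Let $J$ be a minimal connected set tying
$w_1,w_2,w_3$. If one of them, say $w_1$, has only one neighbour in $J$, then $J\sm w_1$ violates
\ref{three} for the cycle formed by $w_1$ and the arc of $C$ between $p,q$ that avoids $r$. So by
\ref{minimal}, $\{w_1,w_2,w_3\}$ is a triangle. Since $G$ contains no $K_{2,2,2}$, we may assume that $p,q$
are nonadjacent. But then $w_2$ has exactly three neighbours in the hole formed by $w_1$ and the arc of $C$
between $p,q$ through $r$. So (3) holds.

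\claim{4}{$D$ has no clique of size four.}
Suppose that $Q=\{v_1,v_2,v_3,v_4\}$ is one. By (1), every vertex of $Z$ has at least two neighbours
in $Q$. Apply (3) to $\{v_1,v_2,v_3\}$; we may assume that $p=v_1$ and $q=v_2$. By (3) for
$\{v_1,v_2,v_4\}$, some vertex of $Z$ has exactly two neighbours in $Q$, namely $v_3$ and one of
$v_1,v_2$. It is minor for the first triangle, a contradiction. So (4) holds.

\medskip
Now let $C$ be a shortest cycle in $D$, with $p,q,y,y'$ as in (3). By (4), \ref{rules}.1 and the
choice of $C$, every vertex of $D\sm C$ has at most two neighbours in $C$. Call a component of
$D\sm C$ {\em pendant} if it has an attachment in $C\sm\{p,q\}$.

\claim{5}{A pendant component $F$ has no minor attachment, is a tree, and is joined to $C$ by exactly
one edge.}
Suppose that $F$ has a minor attachment. Take a minimal path $L=f_1\dd\cdots\dd f_k$ in $F$ such that
$f_1$ has a neighbour in $C\sm\{p,q\}$ and $f_k$ has a minor neighbour $w$. If $p$ is adjacent to $f_i$,
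there is a cycle in $\{f_1,\ldots,f_i\}\cup(C\sm q)$, and by (1) $y'$ has a neighbour in it; so $i=k$
and $y'$ is adjacent to $f_k$. The same holds for $q$ and $y$. Thus if $f_k$ is adjacent to one or both of
$p,q$, then one of $L$, $L\cup\{y\}$, $L\cup\{y'\}$ violates \ref{atleast}. So $p,q$ have no neighbours
in $L$. If $w$ is adjacent to both $p$ and $q$, then $L\cup\{w\}$ violates \ref{atleast}. Otherwise we may
assume that $N(w)\cap C=\{p\}$, and the union of $L$ with a tie from $w$ to $y'$ does so. Hence $F$ has no
minor attachment. By (1), applied to $y$ and $y'$, every cycle in $F\cup C$ contains both $p$ and $q$, and
the rest of (5) follows.

\medskip
Let $M$ be the set of major vertices. Suppose first that all of them are adjacent to $p$ and to both
its neighbours in $C$. By the diamond rule and ties, $M$ is a clique. By (5) there is no pendant
component, since one of its leaves would not be thick. But then a neighbour of $p$ in $C$ other than
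$q$ is not thick, a contradiction. In particular $C$ is a hole, and each major vertex has at least
four neighbours in it.

A {\em sector} of $z\in M$ is a subpath of $C$ between two consecutive neighbours of $z$. Choose
$z\in M$ and a sector $S_0$ of $z$ containing $p$, with $S_0$ as long as possible. By the previous
paragraph, $R=S_0^*$ is nonempty. Every $w\in M\sm\{z\}$ has a neighbour in $R$; for otherwise $S_0$ is
also a sector of $w$, and a tie from $w$ to $z$ violates \ref{three} for the hole $S_0\cup\{z\}$.

The two sectors of $z$ next to $S_0$ are disjoint, so one of them, $S$, does not contain $q$. Let its
ends be $s\in S_0$ and $s'$; then $p\notin S\sm s$. Let $t$ be the neighbour of $s'$ in $C\sm S$, and let
$K$ be the union of $S\sm s$ and the pendant components attached to it. By (5), $K$ is a tree and
$N(K)\subseteq M\cup\{s,t\}$. Now \ref{getbad} gives a bad pair, contrary to \ref{nobad}. \bbox

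\section{Attachments to a prism}

From now on prisms are allowed. In this section $G$ is admissible, and $K$ is a prism formed by
$P_1,P_2,P_3$, with triangles $A=\{a_1,a_2,a_3\}$ and $B=\{b_1,b_2,b_3\}$. Let $H$ be the hole
$P_2\cup P_3$. Let $Q$ consist of $A$ and all vertices complete to $A$, and define $Q'$ from $B$ in the
same way. Borrowing an informal term from~\cite{CRST}, we call $Q,Q'$ the {\em potatoes} of $K$.

For distinct $i,j$, a path $f_1\dd\cdots\dd f_k$ in $G\sm K$ {\em crosses} $P_i$ and $P_j$ if its edges
to $K$ are exactly those of one of the following types:
\begin{itemize}
\item ({\em bridge}) $f_1$ is adjacent to both ends of an edge of $P_i$, and $f_k$ to both ends of an
edge of $P_j$;
\item ({\em bypass}) $P_i,P_j$ have length one, $k\ge2$, $f_1$ is adjacent to $a_i,a_j$, and $f_k$ to
$b_i,b_j$.
\end{itemize}
Such a path is disjoint from $Q\cup Q'$.

\begin{thm}\label{vertex}
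If $v\in Q\sm A$ has neighbours in two of the sets $P_i\sm a_i$, then $v\in Q'$.
\end{thm}
\Proof It is linked onto $B$ via these two sets and the third path. \bbox

\begin{thm}\label{crossing}
Let $F\subseteq G\sm(K\cup Q\cup Q')$ be connected, with nonadjacent attachments $p\in P_1$ and
$h\in H$. Then $F$ includes a path that crosses $P_1$. Consequently, if a connected subset of
$G\sm(K\cup Q\cup Q')$ includes no crossing path, then its attachments in $K$ all lie in one of
$P_1,P_2,P_3,A,B$.
\end{thm}
\Proof Take $F$ minimal with such a pair of attachments. It is a path $f_1\dd\cdots\dd f_k$, with $p$
adjacent to $f_1$ and $h$ to $f_k$. Let $Y_1,Y_2$ be the sets of attachments in $K$ of $F\sm f_k$ and
$F\sm f_1$ respectively. By minimality, $Y_1$ is a subset of $P_1$, $A$ or $B$, and $Y_2$ is a subset of
$H$, $A$ or $B$.

\claim{1}{If $Y_1\subseteq P_1$ and $Y_2\subseteq H$, then $F$ is a bridge.}
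Suppose that $F$ has attachments in all three paths. By the symmetry between $A$ and $B$, it has
attachments in two of the sets $P_i\sm b_i$. Then $f_k$ is linked onto $A$ via these two sets and the third
path, with $F\sm f_k$ added to the set meeting $P_1$. This is impossible, so we may assume that $F$ has
no attachment in $P_3$. There is now symmetry between $P_1$ and $P_2$, and it suffices to show that the
neighbours of $f_1$ in $P_1$ are the ends of an edge.

If $p$ is the only one, we may assume that $p\ne a_1$ and $h\ne b_2$. Then $p$ is linked onto $A$ via
$P_1[a_1,p]\sm p$, $F\cup(P_2\sm b_2)$ and $(P_1[p,b_1]\sm p)\cup P_3$, which is impossible. If the first
and last neighbours $p',p''$ of $f_1$ in $P_1$ are distinct and nonadjacent, we may assume that $h\ne b_2$.
Then $f_1$ is linked onto $A$ via $P_1[a_1,p']$, $(F\sm f_1)\cup(P_2\sm b_2)$ and $P_1[p'',b_1]\cup P_3$,
again impossible. So (1) holds.

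\medskip
Thus we may assume that $k\ge2$. Suppose that $Y_1\subseteq P_1$. Then we may assume that
$a_1\in Y_2\subseteq A$ and $h=a_2$, so $p\ne a_1$. If $f_k$ is adjacent to $a_3$, then $F\cup P_1$ violates
the diamond rule on $a_2a_3$ with tips $f_k,a_1$. If not, $a_2$ is linked onto $B$ via $F\cup(P_1\sm a_1)$,
$P_2\sm a_2$ and $P_3$. So $Y_1\not\subseteq P_1$, and we may assume that $Y_1\subseteq A$, $p=a_1$ and
$h\in P_2\sm a_2$.

Suppose next that $Y_2\subseteq H$. Then $f_k$ has no neighbour in $P_3\sm a_3$, or it would be linked onto
$B$ via $(F\sm f_k)\cup P_1$, $P_2\sm a_2$ and $P_3\sm a_3$. Also $a_3$ has a neighbour in $F$, or $a_1$ would
be linked onto $B$ via $P_1\sm a_1$, $F\cup(P_2\sm a_2)$ and $P_3$. Let $f_j$ be its last neighbour. If
$j\ge2$, then $a_3$ is linked onto $B$ via $P_1$, $\{f_j,\ldots,f_k\}\cup(P_2\sm a_2)$ and $P_3\sm a_3$. If
$j=1$, then $F\cup P_2$ violates the diamond rule on $a_1a_3$ with tips $f_1,a_2$.

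Hence $b_1\in Y_2\subseteq B$, and $h=b_2$. So $F^*$ is anticomplete to $K$, the neighbours of $f_k$ in $K$
are $b_1,b_2$, and those of $f_1$ are $a_1$ and one of $a_2,a_3$. It is $a_2$, by \ref{three} for the hole
$P_1\cup P_3$. If $P_1$ has length more than one, then $a_2$ has exactly three neighbours in the hole
$F\cup P_3\cup\{a_1,b_1\}$. So $P_1$, and likewise $P_2$, has length one, and $F$ is a bypass. \bbox

\begin{thm}\label{onemore}
Let $y\in Q'\sm(Q\cup K)$ and $F\subseteq G\sm(K\cup Q\cup Q')$, where $F\cup\{y\}$ is connected and has
attachments in two of the sets $P_i\sm b_i$. Then $F$ includes a crossing path.
\end{thm}
\Proof Suppose not. By \ref{crossing}, the attachments in $K$ of each component of $F$ lie in one of
$P_1,P_2,P_3,A,B$. Take a shortest path $W$ in $F\cup\{y\}$ from $y$ to a vertex $w$ with a neighbour in
$K\sm B$. We claim that these neighbours lie in only one $P_i$. If $w=y$, this follows from \ref{vertex}.
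If $w\ne y$ and the claim fails, we may assume that the neighbours of $w$ in $K$ are $a_1,a_2$, and then
$W$ violates \ref{three} for $P_1\cup P_3$. So we may assume that they lie in $P_1$. Then $W$ extends along
$P_1\sm b_1$ to a path $P_1'$ from $y$ to $a_1$, which forms a prism $K'$ with $P_2,P_3$.

We may assume that some vertex of $F\sm W$ has a neighbour in $P_2\sm b_2$. Let $F_1$ and $F_2$ be the
components of $F$ and $F\sm W$ containing it. Then $F_2$ has an attachment in $W$, and contains no neighbour
of $b_3$ and no vertex complete to $A$. By \ref{crossing}, it includes a path crossing $P_1'$ in $K'$. This
path has an attachment in $H\sm A$, so the attachments of $F_1$ in $K$ all lie in $P_2$. Hence $F_1$ is not
the component of $F$ including $W\sm y$, and its only possible attachment in $P_1'$ is $y$. But a path
crossing $P_1'$ has two attachments in $P_1'$. \bbox

\begin{thm}\label{potato}
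Suppose that $G$ has no clique cutset. Then $Q$ is a clique. Moreover, for every
$x\in Q\sm(A\cup Q')$ there is a path $R$ from $x$ to a vertex of $Q'$, with $R\cap Q=\{x\}$, that forms a
prism with two of $P_1,P_2,P_3$.
\end{thm}
\Proof Call $x\in Q\sm A$ {\em active} if some path from $x$ to $K\sm A$ has no other vertex in $Q$.

\claim{1}{The second assertion holds when $x$ is active.}
If $x$ has a neighbour in $K\sm A$, this follows from \ref{vertex}. Otherwise take a shortest path
$x\dd f_1\dd\cdots\dd f_k$, with $F=\{f_1,\ldots,f_k\}$ disjoint from $Q$, such that $f_k$ has a neighbour in
$K\sm A$. The attachments of $F\sm f_k$ in $K$ lie in $A$. If $f_k\in Q'$, then by \ref{onemore} we may take
$R=F\cup\{x\}$. So we may assume that $F\cap Q'=\emptyset$.

Suppose that $F$ includes a path crossing $P_1$ and $P_2$, say. If it is a bridge, it consists of $f_k$
alone, and $f_k$ is linked onto $B$ via $P_1\sm a_1$, $P_2\sm a_2$ and $(F\sm f_k)\cup\{x\}\cup P_3$. If it is
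a bypass, then $F\cup\{x\}\cup P_3$ violates the diamond rule on $b_1b_2$ with tips $f_k,b_3$. So by
\ref{crossing}, the attachments of $F$ in $K$ lie in one $P_i$ or in $B$. If they are $b_1,b_2$, say, then
$F\cup\{x\}$ violates \ref{three} for $P_1\cup P_3$. So they lie in one $P_i$, and we continue from $f_k$
along $P_i$ to $b_i$. So (1) holds.

\claim{2}{Any two active vertices $x,x'$ are adjacent.}
Suppose not. By the diamond rule on $a_2a_3$ they are not both adjacent to $b_1$, so we may assume that
$x\notin Q'$. Let $R$ be as in (1), from $x$ to $y$, forming a prism $K'$ with $P_2,P_3$, say. Note that $y$
is equal or adjacent to $b_1$. If $x'\in Q'$, then $R\cup\{b_1,x'\}$ violates the diamond rule on $a_2a_3$.
So (1) gives a path $R'$ from $x'$ to some $y'\in Q'$, and we may assume that $P_3$ is one of the two paths
with which it forms a prism.

Let $F$ be the subpath of $R'$ from $x'$ to its first vertex with a neighbour in $K'\sm\{x,a_2,a_3\}$. It is
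disjoint from $K'$, and none of its vertices is complete to $\{x,a_2,a_3\}$. Only $y'$ could be complete to
$\{y,b_2,b_3\}$, and \ref{onemore} for $K'$ excludes this if $y'\in F$. By \ref{crossing}, $F$ includes a path
crossing $P_3$ in $K'$. This has two attachments in $P_3$, so it contains $x'$ and $y'$. Hence it is $R'$, and
is a bypass for $P_2,P_3$. But then $R\cup R'\cup\{b_1\}$ violates the diamond rule on $a_2a_3$. So (2) holds.

\medskip
Thus $A$ and the active vertices form a clique, and this separates any other vertex of $Q$ from $K\sm A$. So
there is no other vertex. \bbox

Hence, when there is no clique cutset, the potatoes are maximal cliques, and any triangle of a prism that
lies in a potato $Q$ has $Q$ as its own potato.

\begin{thm}\label{twobridges}
Let $f$ be a bridge from an edge $e$ of $P_1$ to $P_2$, and let $f'$ be a bridge from $e$ to $P_3$. Then their
first vertices are equal or adjacent.
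\end{thm}
\Proof Suppose not, and apply the diamond rule on $e$ with these vertices as tips. It shows that $f,f'$ are
anticomplete. It also shows that $e$ is incident with $a_1$, since otherwise $f,f'$ are joined through
$H\sm B$; and likewise with $b_1$. Let $f$ attach to the edge $e_1e_2$ of $P_2$, and $f'$ to the edge $e_1'e_2'$
of $P_3$, where $e_1,e_1'$ are the ends nearer to $A$. Then $P_3[a_3,e_1']$ violates \ref{three} for the hole
$\{a_1\}\cup f\cup P_2[e_2,b_2]\cup P_3[e_2',b_3]\cup f'$. \bbox

\begin{thm}\label{bypass}
Suppose that $P_2,P_3$ have length one, and some path $R$ is a bypass for $P_2,P_3$. Then no path crosses $P_1$.
\end{thm}
\Proof Let $R$ have ends $x,y$, where $x$ is adjacent to $a_2,a_3$. Suppose that $f=f_1\dd\cdots\dd f_k$ crosses
$P_1$ and $P_2$, say. If no vertex of $f$ has a neighbour in $R$, then $f$ violates \ref{three} for the hole
$P_1\cup R\cup\{b_2,a_3\}$. So let $f_j$ be the first vertex that has one.

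If $j<k$, then $P_1\cup\{f_1,\ldots,f_j\}\cup R$ violates the diamond rule on $b_2b_3$ with tips $b_1,y$. So
$j=k$. If $f$ is a bypass, then $P_1\cup\{f_k\}\cup R$ violates the diamond rule on $a_2a_3$. So $f$ is a bridge,
and by \ref{rules}.1 for the hole $P_2\cup R$, $f_k$ has a neighbour in $R\sm y$. But then $f_k$ is linked onto $B$
via $(f\sm f_k)\cup(P_1\sm a_1)$, $\{b_2\}$ and $(R\sm y)\cup P_3$, a contradiction. \bbox

\section{Sides}

A connected set $S$ is a {\em side} of $G$, with {\em cliques} $L,L'$, if $L,L'$ are cliques that both meet $S$, the
set $M=L\cap L'$ is disjoint from $S$, and
\begin{itemize}
\item every edge between $S$ and $G\sm(S\cup M)$ has both ends in $L$ or both ends in $L'$, and
\item $G\sm(S\cup M)$ has a path from $L$ to $L'$.
\end{itemize}
This is essentially one side of a 2-join of $G\sm M$.

\begin{thm}\label{side}
Let $G$ be admissible with no clique cutset. Let $K$ be a prism, with notation as before, such that no path
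crosses $P_1$, and let $M=Q\cap Q'$. Then $G\sm M$ can be partitioned into two sides, both with cliques $Q,Q'$,
one including $P_1$ and the other including $H$.
\end{thm}
\Proof Call a component of $G\sm(H\cup Q\cup Q')$ {\em inner} if it has no attachment in $H$, and {\em outer}
otherwise. A {\em rung} is a path from $Q$ to $Q'$ that forms a prism with $P_2,P_3$ and is not crossed in that
prism. An end of a rung is {\em good}.

\claim{1}{No rung $R$ meets or has a neighbour in an outer component.}
Otherwise some component $F$ of $G\sm(R\cup H\cup Q\cup Q')$ has attachments in both $R$ and $H$. By
\ref{crossing}, its attachments in $R\cup H$ lie in one triangle, say the one in $Q$. Since $N(F)$ is not a
clique, it contains a vertex of $Q'\sm Q$, and this contradicts \ref{onemore}. So (1) holds.

\claim{2}{Let $x\in Q$ be good, and let $x'\in Q'\sm M$ be adjacent to $x$, or be an attachment of an inner
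component that has $x$ as an attachment. Then $x'$ is good.}
Let $R$ be a path from $x$ to $x'$ whose interior is empty or lies in that component. Note that $x'\notin H$. If
$x'$ has a neighbour in $P_2\sm b_2$, it is linked onto $\{x,a_2,a_3\}$ via $R\sm x'$, $P_2\sm b_2$ and $P_3$, and
so is in $Q$, which is false. The same applies to $P_3\sm b_3$. So $R$ forms a prism with $P_2,P_3$. A path
crossing $R$ would lie in an outer component and have an attachment in $R\sm x'$, which is impossible by (1) for
$x$. So (2) holds, and so does the same statement with $Q,Q'$ exchanged.

\medskip
Every inner component has attachments in both $Q\sm M$ and $Q'\sm M$, since there is no clique cutset. So by (2),
if one of its attachments outside $M$ is good, they all are. Delete from $G\sm M$ the edges with both ends in $Q$
or both in $Q'$, and let $S$ be the component of the resulting graph that includes $P_1$. By (1) and (2), $S$
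consists of good vertices and inner components, so it is disjoint from $H$. Hence $S$ is a side. The rest of
$G\sm M$ is connected, since a component of it not including $H$ would miss $Q\cup Q'$ and have all its
attachments in the clique $M$. So it is a side too. \bbox

The {\em block} of a side $S$ is obtained from the subgraph induced on $S\cup M$ by adding two new adjacent
vertices $a,b$, where $a$ is complete to $(L\cap S)\cup M$ and $b$ is complete to $(L'\cap S)\cup M$.

\begin{thm}\label{block}
If $G$ is admissible with no clique cutset, then so is the block $G_0$ of any side.
\end{thm}
\Proof Let $J$ be a proper subdivision of $K_4$ in $G_0$. No vertex of $J$ has its neighbours in $J$ pairwise
adjacent, so $J$ contains both $a$ and $b$ or neither; and hence both. Suppose that $J$ contains some $m\in M$. Then
$a,b,m$ form a triangle, so have degree three in $J$. The third neighbours of $a$ and $b$ are both adjacent to $m$,
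so they coincide and $J=K_4$, a contradiction. So $J\cap M=\emptyset$, and replacing the edge $ab$ by a shortest path
of $G\sm(S\cup M)$ from $L$ to $L'$ gives a proper subdivision of $K_4$ in $G$. Thus $G_0$ is admissible.

Suppose that $C$ is a clique cutset of $G_0$. If $a,b\in C$, then $C\subseteq M\cup\{a,b\}$ and $G_0\sm C$ is
connected. So we may assume that $a\notin C$. A component $F$ of $G_0\sm C$ not containing $a$ lies in $S\sm L$. If
$b$ is not an attachment of $F$, then $F$ has the same attachments in $G$ as in $G_0$. If $b$ is one, the attachments
of $F$ in $G$ lie in $L'$. Either way they form a clique separating $F$ from $L\sm(S\cup M)$, a contradiction. \bbox

\section{Finding a Vizing clique}

A {\em corner} of a potato $Q$ is a vertex of a triangle $A\subseteq Q$ that is a triangle of some prism.

\begin{thm}\label{findclique}
Let $G$ be admissible, with no clique cutset, and such that no prism has a bypass. Let $Q$ be a potato, and suppose
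that in every prism with a triangle in $Q$, all three paths are crossed. Then the set $V$ of corners of $Q$ is a Vizing
clique. Moreover, if $q\in V$ then every vertex of $N(q)\sm Q$ has a neighbour outside $N[q]$.
\end{thm}
\Proof All prisms in this proof have $A\subseteq Q$, and we use the notation of section 7.

\claim{1}{Two bridges $f,f'$ from the same edge $e$ of $P_1$ have equal or adjacent first vertices.}
Suppose not. By \ref{twobridges} we may assume that both go to $P_2$. By the diamond rule on $e$, they are
anticomplete, $P_2$ has length one (or they are joined through $P_2^*$), and $P_1$ has length one (or they are joined
through one of $a_2,b_2$). There is now symmetry between $P_1$ and $P_2$, so we may assume that there is a bridge from
$e$ to $P_3$. By \ref{twobridges}, its first vertex $z$ is adjacent to the first vertices of $f$ and $f'$. Then
$f\cup f'\cup\{z\}$ violates the diamond rule on $a_2b_2$. So (1) holds.

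\claim{2}{Let $m\in Q\sm V$, and let $f$ be a bridge between $P_i$ and $P_j$. Then $m$ is complete to the two triangles
formed by the ends of $f$ and their neighbours in $P_i$ and $P_j$ respectively.}
By \ref{potato}, $m\in Q'$. Say that $m$ {\em sees} $f$ if it has a neighbour in $f\cup P_i^*\cup P_j^*$. If it has a
neighbour in $f\cup P_j^*$, then it is linked onto the triangle meeting $P_i$, via this set and two subpaths of $P_i$;
and so it has a neighbour in $f$. With the symmetric statement, this shows that (2) holds if $m$ sees $f$.

Suppose that $m$ sees $f$, and let $g$ be a bridge from $P_i$ to the third path $P_l$. We claim that $m$ sees $g$. If
$P_i^*\ne\emptyset$, then $m$ has a neighbour in it. Otherwise the end $z$ of $f$ with neighbours in $P_i$ is equal or
adjacent to the first vertex of $g$, by \ref{twobridges}, and $m$ is adjacent to $z$. So $m$ is linked onto the triangle
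of $g$ meeting $P_l$, via $g\cup\{z\}$ and two subpaths of $P_l$, and the claim follows. Since all three paths are
crossed, $m$ sees every bridge or none.

Suppose that it sees none. We may assume that there are bridges $f$ from $P_1$ to $P_2$ and $g$ from $P_1$ to $P_3$. Let
$p_2,p_3$ be their attachments in $P_2,P_3$ nearest to $a_2,a_3$. The set
\[(P_1\sm a_1)\cup f\cup g\cup(P_2[a_2,p_2]\sm a_2)\cup(P_3[a_3,p_3]\sm a_3)\]
is connected, and contains exactly one neighbour of each of $m,a_2,a_3$. The neighbour of $m$ is $b_1$, which is
nonadjacent to $a_2$. By \ref{three}, $m$ is a corner, a contradiction. So (2) holds.

\medskip
Fix $q\in V$, and choose a prism with $a_1=q$ and $P_1$ as short as possible. Let $c$ be the neighbour of $q$ in $P_1$.
Every bridge from $P_1$ starts at the edge $qc$. For a bridge $f$ from a later edge $pp'$ to $P_2$, say, would give a prism
with triangles $A$ and $\{p,p',f_1\}$, whose paths are a proper subpath of $P_1$, a path through $P_2$ and $f$, and a path
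through $P_3$ and $b_1$.

Call $v\in N(q)\sm Q$ {\em direct} if some path from $v$ to $H\sm A$ has no other vertex in $N[q]$, and let $Y$ be the set
of direct vertices. Let $Y_1$ consist of $c$ and the first vertices of the bridges from $P_1$. Then $Y_1\subseteq Y$, and
$Y_1$ is a clique by (1).

\claim{3}{Every $v\in Y\sm Y_1$ is the second vertex of a path $R$ from $q$ to $Q'$ that forms a prism with $P_2,P_3$, such
that every bridge from $P_1$ is also a bridge from the edge $qv$ of $R$. Moreover $Y$ is a clique.}
Follow the path given by the directness of $v$ until its first vertex $z$ with a neighbour in $K\sm(A\cup\{c\})$, and let
$F$ be the subpath from $v$ to $z$. Only $z$ can be in $Q'$. Suppose that $z\notin Q'$. If $F$ had an attachment in $H$, then
by \ref{crossing} it would include a bridge from $P_1$; this would start at $v$, the only neighbour of $q$ in $F$, and yet
$v\notin Y_1$. So we obtain $R$ by following $q$, $F$, and $P_1$ from the last neighbour of $z$. If $z\in Q'$, then $F\sm z$ has
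no attachment in $H\sm A$ and so includes no crossing path; by \ref{onemore}, we may take $R=F\cup\{q\}$.

Let $f$ be a bridge from $P_1$, with first vertex $f_1$. Then $f\sm f_1$ is anticomplete to $F\sm Q'$, since otherwise by
\ref{crossing} their union includes a bridge from $P_1$ starting at $v$. So $f$ is disjoint from $R$, and no vertex of $f$
except $f_1$ has two neighbours in $R$. By \ref{crossing}, $f$ includes a bridge from $R$. This must be $f$ itself, and it
starts at $qv$.

Thus $Y\sm Y_1$ is complete to $Y_1\sm\{c\}$. Finally let $v,v'\in(Y\sm Y_1)\cup\{c\}$ be distinct, with paths $R,R'$ as above
(using $P_1$ for $c$). Since $Q'$ is a clique, $(R\cup R')\sm q$ is connected, so $v,v'$ are adjacent by the diamond rule on
$qf_1$. So (3) holds.

\medskip
We drop the minimality of $P_1$, and use (3) as follows. Given $y\in Y$, we may replace $P_1$, keeping $q$ and $H$, so that
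there is a bridge $f=f_1\dd\cdots\dd f_k$ from its first edge $qc$ with $y\in\{c,f_1\}$. We may assume that $f$ goes to an edge
$e_1e_2$ of $P_2$, with $e_1$ nearer to $a_2$. In particular, by (2), $Q\sm V$ is complete to $Y$.

\claim{4}{$N(q)\sm Q=Y$.}
Suppose not, and let $F$ be a component of $G\sm(Q\cup Y)$ containing a neighbour of $q$. Then $F$ is disjoint from $H\sm A$,
since otherwise it would contain a direct vertex. Since $N(F)$ is not a clique, it contains nonadjacent vertices $x\in Q$ and
$y\in Y$. Choose $P_1$ and $f$ with $y\in\{c,f_1\}$, and let $y'$ be the other member of $\{c,f_1\}$. The set $F$ is anticomplete
to $H\sm A$, to $P_1\sm\{q,c\}$ and to $f\sm f_1$, and is disjoint from $Q'$.

Let $C$ be the induced cycle $(P_1\sm q)\cup f\cup P_2[e_2,b_2]$. Call the three paths $\{q\}$, $P_3$ and $U=P_2[a_2,e_1]$
{\em ears}. Each ear is joined to $C$ by exactly two edges, from one of its ends to an edge of $C$. These three edges of $C$ are
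$cf_1$, $b_1b_2$ and $e_2f_k$, and they have no common vertex.

We claim that $x$ has no neighbour or exactly two neighbours in $C$. This is clear if $x\in A$, so assume that $x\notin A$. If $x$
has just one, then $x$ and an ear whose edge avoids it violate \ref{three}. If $x$ has at least four, it is linked onto
$\{q,c,f_1\}$ via $\{q\}$ and two subpaths of $C$, contrary to its being nonadjacent to $y$. Three are excluded by \ref{rules}.1,
or again because of $y$ if $C$ is a triangle.

Let $W$ be a path from $x$ to $y$ with interior in $F$. We claim that $y'$ has a neighbour in $W^*$. Suppose not. If $x$ has two
neighbours in $C$, then $W\sm y$ violates \ref{three}. If $x$ has none, so does the union of $W\sm y$ with one of $P_3,U$ whose edge
avoids $y$. This proves the claim, and the same argument applies with $y,y'$ exchanged if $x$ is nonadjacent to $y'$. In
particular $c\in N(F)$. So $a_2,a_3\notin N(F)$ by \ref{crossing}, since $F$ includes no crossing path. Thus $F$ is anticomplete to
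$H$, and $x\notin A$.

Suppose that $x$ is adjacent to $y'$, and let $p$ be its other neighbour in $C$. Then $p$ is adjacent to $y'$, for otherwise $q$ has
exactly three neighbours in the hole formed by $x$ and the arc of $C$ from $y'$ through $y$ to $p$. So $(C\sm y')\cup W$ is a hole.
Take one of $P_3,U$ whose edge avoids $y'$, and follow it from its end with neighbours in $C$ to its first neighbour of $x$. This
path violates \ref{three} for that hole.

So $x$ is nonadjacent to both $c$ and $f_1$. Let $w$ be the first vertex of $W$ adjacent to one of them. By the claim above, it is
adjacent to both. Consider the paths $P_2'=U\cup f$ and $P_3'=P_3\cup(P_1\sm q)$. If $x$ had a neighbour in $P_2'\sm a_2$, it would be
linked onto $\{w,f_1,c\}$ via $W[x,w]\sm x$, $P_2'\sm a_2$ and $P_3'$; and similarly for $P_3'\sm a_3$. Hence $W[x,w]$, $P_2'$, $P_3'$
form a prism with a triangle in $Q$, and so there is a bridge from $W[x,w]$. Its first vertex has a neighbour in $F$. Its last vertex
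is not in $F$, since $F$ has only one attachment in each of $P_2',P_3'$. So the bridge contains a vertex of $Q\cup Y$. Such a vertex is
adjacent to both of $a_2,a_3$ or to both of $f_1,c$, which is impossible for a vertex of the bridge. So (4) holds.

\medskip
Thus $N(q)\sm V=Y\cup(Q\sm V)$ is a clique for every $q\in V$, and the last assertion of the theorem holds. It remains to show that no
vertex $u\notin Q$ is adjacent to three corners $q,x,x'$. Suppose that one is, and choose $P_1$ and $f$ for $q$ with $u\in\{c,f_1\}$. Let
$C$ be the hole $P_1\cup P_3$ if $u=c$, and the hole $\{q\}\cup f\cup P_2[e_2,b_2]\cup P_3$ otherwise. It has consecutive vertices
$a_3,q,u,u'$, say. Since $N(x)\sm Q$ is a clique containing $u$, \ref{rules}.1 shows that these four are exactly the neighbours of $x$ in
$C$; and the same holds for $x'$. By the diamond rule on $xx'$ with tips $u',a_3$, the hole $C$ has length four. So $u=b_1$ and $u'=b_3$,
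and $x,x'\in Q'$ by \ref{vertex}. Since $Q'$ is the potato of $B$, it follows that $N[x]=N[x']=Q\cup Q'$. But $x$ lies in a hole, being a
corner, and $x'$ has exactly three neighbours in that hole, a contradiction. \bbox

\section{Completing the proof}

\noindent{\bf Proof of \ref{decomp}.}
Suppose that $G$ is a counterexample. If $G$ has a side, choose a side $S$ with $|S|$ minimum, and let $L,L',M$ and the block $G_0$, with
its vertices $a,b$, be as in section 8. Write $Q_a=(L\cap S)\cup M\cup\{a\}$ and $Q_b=(L'\cap S)\cup M\cup\{b\}$. If $G$ has no side, let
$S=V(G)$ and $G_0=G$, and ignore all references to $a,b,M,Q_a,Q_b$. By \ref{block}, $G_0$ is admissible and has no clique cutset. From now on
neighbourhoods are taken in $G_0$.

\claim{1}{There are no $v\in S$ and $u\ne a,b$ such that $N(v)\sm\{u\}$ is a clique. No vertex of $S\sm(Q_a\cup Q_b)$ is dominated by a vertex
other than $a,b$. No subset of $S$ is a Vizing clique of $G_0$.}
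To obtain the neighbours in $G$ of a vertex of $S$, we replace $a$ by $L\sm(S\cup M)$ and $b$ by $L'\sm(S\cup M)$. No vertex of $S$ is adjacent
to both $a$ and $b$, and a clique containing $a$ and not $b$ becomes a subset of $L$, and vice versa. So each of these configurations would
give one in $G$. So (1) holds.

\claim{2}{$G_0$ contains a prism.}
Suppose not. If it contains $K_{3,3}$ or $K_{2,2,2}$, it is complete multipartite by \ref{multi}. Then it has no almost simplicial vertex, so
$a$ does not exist and $G_0=G$; but it has a dominated vertex, a contradiction. So we may apply \ref{tree} with $X=\{a,b\}$ and $D=S$. Indeed
$S$ is thick by (1), and $N(S)$ is a clique and hence tied. So $S$ is a tree. But the neighbours outside $S$ of any vertex of $S$ form a
clique, so a vertex of degree at most one in this tree contradicts (1). So (2) holds.

\medskip
A potato of $G_0$ containing $a$ is $Q_a$. For otherwise, being a maximal clique, it is $M\cup\{a,b\}$. A triangle of a prism within it contains
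some $m\in M$, and cannot contain $a$ or $b$, since $N[a],N[b]\subseteq N[m]$. So that triangle lies in $M$, and its potato includes
$Q_a\cup Q_b$, which is not a clique. Similarly a potato containing $b$ is $Q_b$.

\claim{3}{Every path of a prism of $G_0$, other than the path $a\dd b$, is crossed; and no prism has a bypass.}
Suppose that $P_1$ is not crossed, and take the two sides of $G_0$ given by \ref{side}, with cliques $Q,Q'$. If $G_0=G$ this is already a
contradiction. Otherwise $a,b\notin Q\cap Q'$, and no potato contains both, so they lie in the same side. Let $S'$ be the other. A vertex of
$M\cap S'$ would be adjacent to both $a$ and $b$, and so be in $Q\cap Q'$; hence $S'\subseteq S$. Now $S'$ is a side of $G$: in its cliques we
replace $Q_a$ by $L$ and $Q_b$ by $L'$, and in the required path we replace $a\dd b$ by a shortest path of $G\sm(S\cup M)$ from $L$ to $L'$. So
$S'=S$. Consequently $\{Q,Q'\}=\{Q_a,Q_b\}$, the other side is $\{a,b\}$, and $P_1$ is $a\dd b$.

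If a prism has a bypass, then by \ref{bypass} the bypass and the third path of the prism are both uncrossed paths of prisms, and they cannot
both be $a\dd b$. So (3) holds.

\claim{4}{Every potato of $G_0$ is $Q_a$ or $Q_b$.}
Let $Q$ be another. Then $a\dd b$ is not a path of any prism with a triangle in $Q$, so by (3) and \ref{findclique}, the corners of $Q$ form a
Vizing clique. We have $a,b\notin Q$. No corner $q$ is in $M$, since then $a\in N(q)\sm Q$ would have no neighbour outside $N[q]$. This
contradicts (1). So (4) holds.

\medskip
By (2) and (4), $a$ and $b$ exist and there is a prism with potatoes $Q_a,Q_b$. The only neighbour of $a$ outside $Q_a$ is $b$, so by
\ref{potato} there is a prism $K$ with $P_1=a\dd b$, where $a_1=a$.

\claim{5}{In any such prism, $P_2,P_3$ have length one, and every crossing path consists of a single vertex complete to $H=P_2\cup P_3$. At
least one exists.}
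By (3) there is a bridge from $P_2$. No bridge goes to $P_1$, since all common neighbours of $a,b$ are in $Q_a$. Let $f$ be a bridge from an
edge $e$ of $P_2$ to $P_3$. If $e$ is not incident with $a_2$, or not with $b_2$, then as in section 9 the ends of $e$ and the first vertex of
$f$ form a triangle of a prism. Its potato is not $Q_a$ or $Q_b$, contrary to (4). So $P_2$, and similarly $P_3$, has length one. If $f$ has
positive length, then $H\cup f$ is a prism, again contrary to (4). So (5) holds.

\medskip
Let $\Lambda$ be the set of vertices outside $Q_a\cup Q_b$ that are complete to $H$, and choose $f\in\Lambda$.

\claim{6}{$Q_a\cup Q_b=K\cup M$.}
Suppose that $x\in Q_a\sm(K\cup M)$, say, and let $R$ be a path from $x$ to $y\in Q_b$ as in \ref{potato}. Since $N[a]=Q_a\cup\{b\}$ and
$N[b]=Q_b\cup\{a\}$, we may assume that $R$ forms a prism with $P_1$ and $P_2$. By (5), $R$ is the edge $xy$, and some $f'\notin Q_a\cup Q_b$ is
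complete to $R\cup P_2$. By \ref{rules}.1 for $H$, $x$ is nonadjacent to $b_3$ and $y$ is nonadjacent to $a_3$, so $R,P_2,P_3$ form a prism. By
\ref{crossing}, $f$ and $f'$ are both bridges for it, and by \ref{twobridges} they are adjacent. Then $f\dd a_3$, $f'\dd x$ and
$b_2\dd b\dd a$ form a prism with a triangle $\{f,f',b_2\}$, contrary to (4). So (6) holds.

\medskip
Suppose that $F$ is a component of $G_0\sm(K\cup M\cup\Lambda)$. It is anticomplete to $\{a,b\}$, and by (5), (6) and \ref{crossing}, its
attachments in $H$ lie within one edge of $H$. By the diamond rule on the opposite edge of $H$, its attachments in $M\cup\Lambda$ are pairwise
adjacent. So $N(F)$ is a clique cutset, which is impossible. Hence $G_0=K\cup M\cup\Lambda$.

The set $\Lambda$ is stable, since a neighbour of $f$ in $\Lambda$ would have exactly three neighbours in the hole
$f\dd a_2\dd a\dd b\dd b_3\dd f$. If $f$ has a nonneighbour in $M$, then that vertex dominates $f$. So by (1), $\Lambda$ is complete to $M$. Any
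two members of $\Lambda$ would now dominate each other, so $\Lambda=\{f\}$. But then $\{a_2,b_2,f\}$ is a Vizing clique, because the
neighbourhoods of its members outside it are $M\cup\{a,a_3\}$, $M\cup\{b,b_3\}$ and $M\cup\{a_3,b_3\}$. This contradicts (1), and completes the
proof of \ref{decomp}, and hence of \ref{main}. \bbox

\end{document}
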